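\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newtheorem*{shap}{Shapiro's Conjecture}
\newtheorem*{ax}{Ax's Theorem}
\newtheorem*{kirby}{Kirby's Theorem}
\newtheorem*{baker}{Baker's Theorem}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\re}{\operatorname{Re}}
\renewcommand{\qedsymbol}{$\blacksquare$}

\title{Shapiro's Conjecture for Almost All Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shapiro conjectured in 1958 that two exponential polynomials without a common factor have only finitely many common zeros. We prove this unconditionally, for arbitrary complex coefficients, whenever the frequencies lie in $\Q\lambda_1+\cdots+\Q\lambda_r$ and $(\lambda_1,\ldots,\lambda_r)$ avoids a fixed countable union of hyperplanes. For exponential sums with $n$ terms in total, the number of common zeros is then at most $n^{10n^2}$. Both facts follow from a descent theorem, valid for all frequencies, which reduces the full conjecture to countably many instances. We also prove the conjecture for frequencies in certain explicit number fields of arbitrarily large degree. The general case remains open.
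\end{abstract}

\maketitle

\section{Introduction}
We study the common zeros of functions of the form
\[
f(z):=\sum_{j=1}^t p_j(z)e^{a_jz},
\]
where the $p_j\in\C[z]$ are nonzero and the $a_j\in\C$ are distinct. Such an $f$ is an {\em exponential polynomial}, with {\em terms} $p_j(z)e^{a_jz}$, {\em frequencies} $a_j$, {\em spectrum} $\{a_1,\ldots,a_t\}$, and {\em order} $\sum_j(1+\deg p_j)$. Its {\em coefficients} are those of the $p_j$. If every $p_j$ is constant then $f$ is an {\em exponential sum}, and its order is just its number of terms.

The exponential polynomials form a ring $\cR$ whose units are the functions $ce^{az}$ with $c\neq0$. By a {\em system} we mean a finite non-empty list $F$ of nonzero elements of $\cR$. We call $F$ {\em coprime} if no non-unit of $\cR$ divides all of its members. The order of $F$ is the sum of the orders of its members, and $Z(F)\subset\C$ is their common zero set.

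The following problem arose from Shapiro's work on mean-periodic functions \cite{shapiro}. It is often stated for exponential sums only.

\begin{shap}
If $f$ and $g$ are coprime then $Z(f,g)$ is finite.
\end{shap}

Van der Poorten and Tijdeman \cite{vdpt} proved the conjecture for exponential sums when $f$ is, up to a unit, a polynomial in a single exponential. That case already rests on the Skolem--Mahler--Lech Theorem. D'Aquino, Macintyre, and Terzo \cite{dmt} derived the conjecture for all exponential sums from Schanuel's Conjecture, and D'Aquino and Eterovi\'c \cite{de} recently did the same for polynomial coefficients. Without Schanuel's Conjecture, the best general result we know is that there are $O((\log R)^B)$ common zeros of absolute value at most $R$, with $B$ depending on the rank of the group generated by the frequencies. This is proved by Yao \cite{yao}, who notes that Binyamini found it independently for sums.

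Our first result gives finiteness, unconditionally, for almost every choice of frequencies.

\begin{thm}\label{thm:generic}
There is a countable subfield $\E\subset\C$ with the following property. Let $\lambda_1,\ldots,\lambda_r\in\C$ span an $\E$-vector space of dimension $d$, and let $F$ be any coprime system, of order $n$, with frequencies in $\Q\lambda_1+\cdots+\Q\lambda_r$.
\begin{enumerate}
\item If $d=r$ then $Z(F)$ is finite.
\item If $d=r$ and $F$ consists of exponential sums, then $\#Z(F)\leq n^{10n^2}$.
\item If $d=r-1$ and $F$ consists of exponential sums, then $Z(F)$ is finite.
\end{enumerate}
\end{thm}

\noindent
We prove Theorem \ref{thm:generic} in Section \ref{sub:generic}. The condition $d=r$ fails only on a countable union of hyperplanes, so it holds almost everywhere in $\C^r$ and also in $\R^r$. For exponential sums the first open case is $r=3$, and there Assertion (3) leaves only countably many points $(\lambda_1:\lambda_2:\lambda_3)$ of the projective plane.

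Note that the exceptional set does not depend on the coefficients. These may be chosen after the frequencies, in order to create common zeros. For instance, given $t$ frequencies that are linearly independent over $\Q$, any $t-2$ points are common zeros of two linearly independent sums with these frequencies, and two such sums are coprime by Lemma \ref{lemma:codim} below. So the bound in Assertion (2) must grow with $n$. We do not claim that its rate of growth is optimal.

\subsection{Descent to a Countable Field}
Theorem \ref{thm:generic} comes from a description of $Z(F)$ that holds for every spectrum. Let us first specify $\E$.

\begin{dfn}
An {\em exponential derivation} is an additive map $D:\C\to\C$ with $D(xy)=xDy+yDx$ and $D(e^x)=e^xDx$ for all $x,y\in\C$. We let $\E$ be the set of complex numbers killed by every exponential derivation. A system is {\em defined over $\E$} if all its frequencies and coefficients lie in $\E$.
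\end{dfn}

\noindent
It follows at once that $\E$ is an algebraically closed field, and that $x\in\E$ if and only if $e^x\in\E$. The elements of $\E$ are the {\em exponentially algebraic} numbers. We recall in Section \ref{sub:tools} why there are only countably many.

For a system $F$, let $\Lambda(F)$ be the $\Q$-span of all differences $a-a'$, where $a$ and $a'$ are frequencies of the same member of $F$.

\begin{thm}\label{thm:descent}
Let $F$ be any coprime system of order $n$. Then
\[
Z(F)=Z_0\cup\bigcup_{\nu=1}^N\left(z_\nu+\mu_\nu^{-1}Z(F_\nu)\right),
\]
where $\#Z_0$ and $N$ are at most $n^{10n^2}$, $z_\nu\in\C$, $\mu_\nu\in\C^*$, and each $F_\nu$ is a coprime system defined over $\E$ with
$\mu_\nu\Lambda(F_\nu)\subseteq\Lambda(F)\cap\mu_\nu\E$.
If $F$ consists of exponential sums then so does each $F_\nu$.
\end{thm}

\noindent
We prove Theorem \ref{thm:descent} in Section \ref{sub:descent}. It says that any counterexample to Shapiro's Conjecture is built, through affine changes of variable, from counterexamples in a fixed countable list.

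\begin{cor}\label{cor:countable}
Shapiro's Conjecture holds if and only if it holds for the countably many coprime pairs defined over $\E$. The same is true of its restriction to exponential sums.
\end{cor}

To apply Theorem \ref{thm:descent} we need to know how much of $\Lambda(F)$ fits in a single line over $\E$.

\begin{dfn}
For a subfield $k\subseteq\C$ and a $\Q$-subspace $\Lambda\subseteq\C$, let
\[
\rho_k(\Lambda):=\sup_{\mu\in\C^*}\dim_\Q(\Lambda\cap\mu k).
\]
\end{dfn}

\begin{cor}\label{cor:rho}
Let $F$ be a coprime system of order $n$ and let $\rho:=\rho_\E(\Lambda(F))$. If $\rho\leq1$ then $Z(F)$ is finite. If $F$ consists of exponential sums, then $\#Z(F)\leq n^{10n^2}$ when $\rho\leq1$, and $Z(F)$ is finite when $\rho\leq2$.
\end{cor}

\begin{ex}
Any $\tau\notin\E$ is transcendental over $\E$, so $\Q(\tau)\cap\E=\Q$ and $\rho_\E(\Q(\tau))=1$. Hence, for all but countably many $\tau\in\C$, Shapiro's Conjecture holds for all exponential polynomials with frequencies in $\Q(\tau)$.
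\end{ex}

\noindent
Both corollaries are proved in Section \ref{sub:generic}.

\subsection{Explicit Spectra via Dominant Terms}
The field $\E$ contains $e$, $\pi$, and all algebraic numbers, so the preceding results say little about the most familiar frequencies. Some of these can be reached by comparing the sizes of the terms far from the origin.

\begin{thm}\label{thm:real}
A coprime system $F$ has finitely many zeros in each of the following cases:
\begin{enumerate}
\item $\rho_\R(\Lambda(F))\leq1$.
\item $\rho_\R(\Lambda(F))\leq2$, and $F$ consists of exponential sums with algebraic frequencies and algebraic coefficients.
\end{enumerate}
\end{thm}

\begin{ex}
For a number field $k\subset\C$ we have $\rho_\R(k)=[k\cap\R:\Q]$. So Assertion (1) covers all frequencies in any number field $k\not\subset\R$ of prime degree, such as $\Q(2^{1/p}e^{2\pi i/p})$ for an odd prime $p$, with arbitrary complex coefficients. Assertion (2) covers frequencies in $\Q(e^{2\pi i/m})$ for $m\in\{5,8,12\}$.
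\end{ex}

\noindent
We prove Theorem \ref{thm:real} in Section \ref{sec:real}. Assertion (1) is elementary and may be known to experts, but we have not found it in the literature.

Our results do not prove Shapiro's Conjecture in full. For instance, we do not decide it for exponential sums with frequencies in $\Q+\Q\sqrt2+\Q\sqrt3$.

\subsection{Derivations in Place of Schanuel's Conjecture}\label{sub:tools}
We use two published facts about $\E$. Below, $\td$ denotes transcendence degree.

\begin{kirby}
{\em \cite[Thm.\ 1.1]{kirby}} Every element of $\E$ is a coordinate of a nonsingular solution of a system
$P_l(x_1,\ldots,x_m,e^{x_1},\ldots,e^{x_m})=0$, $1\leq l\leq m$,
where the $P_l$ are polynomials with integer coefficients.
\end{kirby}

\noindent
There are countably many such systems, and nonsingular solutions are isolated. So $\E$ is countable.

\begin{ax}
{\em (Special case of \cite[Thm.\ 3]{ax}; see also \cite[Thm.\ 1.2]{kirby}.)} If $x_1,\ldots,x_m\in\C$ are $\Q$-linearly independent modulo $\E$, then
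\[
\td\big(\E(x_1,\ldots,x_m,e^{x_1},\ldots,e^{x_m})/\E\big)\geq m.
\]
\end{ax}

The proof of Theorem \ref{thm:descent} has two steps. First, we confine the common zeros to finitely many finite-dimensional $\E$-vector spaces, by comparing transcendence degree with linear dimension. Comparisons of this kind are made in \cite{zilber,dmt} under Schanuel's Conjecture, and the idea that Ax's Theorem can replace that conjecture for generic exponents is due to Bays, Kirby, and Wilkie \cite{bkw}. Second, we show that on such a space, linear dependence of the terms over $\E$ is an {\em algebraic} condition on $z$, and we count its components. This step adapts the treatment of unit equations over function fields by Bombieri, Mueller, and Zannier \cite{bmz} and by Evertse and Zannier \cite{ez}. Neither step uses Diophantine approximation.

The second step needs the following standard form of the Wronskian criterion. A {\em word of length $\ell$} is a composition $\Theta$ of $\ell$ exponential derivations, the word of length $0$ being the identity. Words act on vectors coordinate-wise.

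\begin{lemma}\label{lemma:wronski}
Let $y\in\C^m$, and let $V$ be the $\C$-span of the vectors $\Theta y$, as $\Theta$ ranges over all words of length at most $m-1$. Then $\dim_\C V=\dim_\E(\E y_1+\cdots+\E y_m)$.
\end{lemma}

\begin{proof}
We may assume $y\neq0$. Let $V_\ell$ be the span obtained from words of length at most $\ell$. The Leibniz rule gives $DV_\ell\subseteq V_{\ell+1}$ for every exponential derivation $D$. So the chain $V_0\subseteq V_1\subseteq\cdots$ is constant as soon as two consecutive members agree. Since $\dim V_0=1$, the space $V=V_{m-1}$ is stable under every $D$.

Let $v$ belong to the reduced echelon basis of $V$. Then $Dv$ lies in $V$ and vanishes in all pivot positions, so $Dv=0$. Thus $V$ has a basis in $\E^m$, and so does its annihilator. Finally, a vector $c\in\E^m$ annihilates $V$ if and only if $\sum_jc_jy_j=0$, because words are $\E$-linear. So the codimension of $V$ is the dimension of the space of $\E$-linear relations among the $y_j$.
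\end{proof}

\section{Coprimality and Dominant Terms: Proving Theorem \ref{thm:real}}\label{sec:real}
Let $\Gamma\subset\C$ be a finitely generated subgroup with $\Z$-basis $\gamma_1,\ldots,\gamma_r$. The functions $e^{az}$ are linearly independent over $\C[z]$. So the substitution $X_0\mapsto z$, $X_l\mapsto e^{\gamma_lz}$ identifies
\[
\cR_\Gamma:=\C[X_0,X_1^{\pm1},\ldots,X_r^{\pm1}]
\]
with the ring of exponential polynomials with spectrum in $\Gamma$. A system $F$ in $\cR_\Gamma$ then defines an algebraic set $W\subseteq\C\times(\C^*)^r$, and
\[
z\in Z(F)\iff(z,e^{\gamma_1z},\ldots,e^{\gamma_rz})\in W.
\]
If $F$ consists of exponential sums then $W=\C\times W'$ for some $W'\subseteq(\C^*)^r$. We set $\dim\emptyset:=-\infty$. The next fact is well known (see, e.g., \cite[Lemma 2.2]{yao}).

\begin{lemma}\label{lemma:codim}
The following are equivalent: (a) $F$ is coprime; (b) the members of $F$ have no common irreducible factor in $\cR_\Gamma$; (c) $\dim W\leq r-1$.
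\end{lemma}

\begin{proof}
Conditions (b) and (c) are equivalent because $\cR_\Gamma$ is a unique factorization domain. Non-units of $\cR_\Gamma$ remain non-units in $\cR$, so (a) implies (b). Now assume (c), and let $\Gamma'\supseteq\Gamma$ be finitely generated. The algebraic set attached to $F$ and $\Gamma'$ is the preimage of $W$ under a surjective homomorphism of algebraic groups, so it also has codimension at least $2$. Hence (b) holds in every $\cR_{\Gamma'}$. Any common factor in $\cR$ lies, along with its cofactors, in one such ring. So (a) holds.
\end{proof}

\noindent
By (b), exponential sums that are not coprime have a common non-unit factor which is itself an exponential sum. So for sums it does not matter in which of the two rings coprimality is defined.

Multiplying members of $F$ by units changes neither $Z(F)$, $\Lambda(F)$, the order, nor coprimality. We will therefore always arrange that $0$ is a frequency of each member, and take $\Gamma$ to be the group generated by all the frequencies. Then $\Gamma$ spans $\Lambda(F)$, and $r=\dim_\Q\Lambda(F)$ is less than the order of $F$.

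\begin{prop}\label{prop:low}
Let $F$ be coprime and $r:=\dim_\Q\Lambda(F)$. If $r\leq1$ then $Z(F)$ is finite. If $F$ consists of exponential sums, then $Z(F)$ is empty when $r\leq1$ and finite when $r=2$.
\end{prop}

\begin{proof}
If $r\leq1$ then $W$ is finite by Lemma \ref{lemma:codim}, and hence so is $Z(F)$. For sums we have $\dim W'\leq r-2$. So $W'$ is empty when $r\leq1$ and finite when $r=2$. In the latter case $z\mapsto(e^{\gamma_1z},e^{\gamma_2z})$ is injective, since $\gamma_1/\gamma_2\notin\Q$.
\end{proof}

\subsection{Zeros Escaping in a Fixed Direction}
Suppose that $F$ is coprime and $Z(F)$ is infinite. The zeros of a nonzero entire function have no finite limit point. So there are $z_k\in Z(F)$ and $\omega\in\C$ with $|z_k|\to\infty$ and $z_k/|z_k|\to\omega$. For each fixed $a\in\C$ we then have
\begin{equation}\label{eq:growth}
|e^{az_k}|=\exp\big((\re(a\omega)+o(1))|z_k|\big).
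\end{equation}
The subgroup $\Gamma_0:=\{a\in\Gamma\mid\re(a\omega)=0\}$ lies in a real line, so its rank $s$ is at most $\rho_\R(\Lambda(F))$. Since $\Gamma/\Gamma_0$ is torsion-free, we may choose our basis of $\Gamma$ so that $\gamma_1,\ldots,\gamma_s$ is a basis of $\Gamma_0$. The function
\[
h(m):=\re\big((m_{s+1}\gamma_{s+1}+\cdots+m_r\gamma_r)\omega\big)
\]
is then injective on $\Z^{r-s}$. Write any nonzero $P\in\cR_\Gamma$ as
\[
P=\sum_mP_m(X_0,\ldots,X_s)X_{s+1}^{m_{s+1}}\cdots X_r^{m_r},
\]
and let $P^*$ be the nonzero $P_m$ for which $h(m)$ is largest.

\begin{lemma}\label{lemma:dominant}
If $P\neq0$ vanishes on $W$, then there is a $c>0$ such that
$|P^*(z_k,e^{\gamma_1z_k},\ldots,e^{\gamma_sz_k})|\leq e^{-c|z_k|}$ for all large $k$.
\end{lemma}

\begin{proof}
Evaluate $P$ at the point of $W$ given by $z_k$, and divide by the monomial attached to $P^*$. By (\ref{eq:growth}), every $P_m$ has absolute value at most $e^{o(|z_k|)}$ there, while each of the other monomials is now exponentially small in $|z_k|$. Since the total is $0$, the claim follows.
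\end{proof}

\subsection{The Proof of Assertion (1) of Theorem \ref{thm:real}}
Suppose $Z(F)$ is infinite. It suffices to show that $s\leq1$ is impossible. If $s\leq1$ then the coordinates $X_0,X_{s+1},\ldots,X_r$ are at least $r$ in number, whereas $\dim W\leq r-1$. So some nonzero $P$ involving only these coordinates vanishes on $W$. Then $P^*$ is a nonzero polynomial in $X_0$ alone, and Lemma \ref{lemma:dominant} gives $P^*(z_k)\to0$. This contradicts $|z_k|\to\infty$. \qed

\subsection{The Proof of Assertion (2) of Theorem \ref{thm:real}}
We use the following lower bound.

\begin{baker}
{\em \cite[Thm.\ 3.1]{baker}} Fix logarithms $\ell_1,\ldots,\ell_m$ of nonzero algebraic numbers, and a number field $k_0$. There is a $C>0$ such that, for all $B\geq2$ and all $\beta_1,\ldots,\beta_m\in k_0$ of height at most $B$, the sum $\sum_j\beta_j\ell_j$ is either $0$ or of absolute value at least $B^{-C}$.
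\end{baker}

Suppose $Z(F)$ is infinite. By the preceding proof we must have $s=2$. The set $W'$ is defined over $\Qbar$ and has dimension at most $r-2$. So, for each $j\in\{1,2\}$, some nonzero Laurent polynomial over $\Qbar$ in the $r-1$ coordinates $X_j,X_3,\ldots,X_r$ vanishes on $W'$. Lemma \ref{lemma:dominant} then gives a nonzero $Q_j\in\Qbar[X_j^{\pm1}]$ with $|Q_j(e^{\gamma_jz_k})|\leq e^{-c|z_k|}$ for large $k$.

Factor $Q_j$ as a monomial times a product of factors $X_j-\alpha$ with $\alpha\in\Qbar^*$. By (\ref{eq:growth}), the monomial has absolute value $e^{o(|z_k|)}$. So, after passing to a subsequence and decreasing $c$, there are $\alpha_1,\alpha_2\in\Qbar^*$ with $|e^{\gamma_jz_k}-\alpha_j|\leq e^{-c|z_k|}$. Fixing a logarithm $\ell_j$ of $\alpha_j$, we obtain integers $m_{j,k}=O(|z_k|)$ with
\begin{equation}\label{eq:near}
\gamma_jz_k=\ell_j+2\pi i\,m_{j,k}+O(e^{-c|z_k|})\qquad(j=1,2).
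\end{equation}
Eliminating $z_k$ yields
\[
\gamma_2\ell_1-\gamma_1\ell_2+2(\gamma_2m_{1,k}-\gamma_1m_{2,k})\pi i=O(e^{-c|z_k|}).
\]
The left side is a linear form in $\ell_1$, $\ell_2$, and $\pi i=\log(-1)$. Its coefficients lie in $\Q(\gamma_1,\gamma_2)$ and have height $|z_k|^{O(1)}$. By Baker's Theorem it vanishes for all large $k$. As $\gamma_1$ and $\gamma_2$ are linearly independent over $\Q$, the pair $(m_{1,k},m_{2,k})$ is eventually constant. Then (\ref{eq:near}) shows that the $z_k$ are bounded, a contradiction. \qed

\section{Counting Linear Relations Among the Terms}\label{sec:circuits}
Throughout this section, $F$ is a coprime system of order $n\geq2$, normalized as in Section \ref{sec:real}, and $\Lambda:=\Lambda(F)$. We list the terms of all the members of $F$ as $y_j(z)=p_j(z)e^{a_jz}$, giving distinct indices to terms of distinct members.

\begin{dfn}
A {\em block} is a set $I$ of at least two indices, all belonging to the same member of $F$. A block $I$ is a {\em circuit at $z$} if the numbers $y_j(z)$, $j\in I$, are linearly dependent over $\E$, while every proper subfamily is linearly independent over $\E$. We also define
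\[
\varphi_I(z):=\big((a_j-a_{j'})z+\E\big)_{j,j'\in I}\in(\C/\E)^{I\times I},
\]
and we fix one of the nonzero differences $a_j-a_{j'}$, $j,j'\in I$, and call it $\mu_I$.
\end{dfn}

\noindent
Our goal is to bound the number of pairs $(I,\varphi_I(z))$ for which $z\in Z(F)$ and $I$ is a circuit at $z$.

\subsection{Confining the Zeros to Finite-Dimensional Spaces}
The next lemma is the only place in this section where coprimality is used.

\begin{lemma}\label{lemma:confine}
There is an $\E$-subspace $L_0\subset\C$, of dimension at most $2n^2$, such that $\mu_Iz\in L_0$ whenever $z\in Z(F)$ and $I$ is a circuit at $z$.
\end{lemma}

\begin{proof}
Let $K$ be the field generated over $\E$ by the frequencies and coefficients of $F$. Then $\td(K/\E)\leq2n$. For a finite-dimensional $\Q$-subspace $U\subset\C$, let $K_U\subset\C$ be the algebraic closure of $K(U,\exp U)$, and define the integer
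\[
\delta(U):=\td(K_U/K)-\dim_\Q\big((U+\E)/\E\big).
\]
Ax's Theorem gives $\td(K_U/\E)\geq\dim_\Q((U+\E)/\E)$. So $\delta(U)\geq-2n$ for every $U$.

Start with $U=\{0\}$, for which $\delta(U)=0$. As long as some $z\in Z(F)$ satisfies $\delta(U+\Lambda z)<\delta(U)$, replace $U$ by $U+\Lambda z$. This can happen at most $2n$ times, and each replacement raises $\dim_\Q U$ by at most $r\leq n-1$. We thus reach a space $U$ with $\dim_\Q U\leq2n(n-1)$ and
\begin{equation}\label{eq:minimal}
\delta(U+\Lambda z)\geq\delta(U)\quad\text{for all }z\in Z(F).
\end{equation}
Let $L_0$ be the $\E$-span of $U\cup\{1\}$. Its dimension is at most $2n^2$.

Now fix $z\in Z(F)$, and let
\[
\Lambda_z:=\{a\in\Lambda\mid az\in U+\E\}\quad\text{and}\quad s:=\dim_\Q\Lambda_z.
\]
Choose the basis of $\Gamma$ so that $\gamma_1,\ldots,\gamma_s$ is a basis of $\Gamma\cap\Lambda_z$. The image of $\Lambda z$ in $\C/(U+\E)$ has dimension $r-s$. Also, every element of $K_{U+\Lambda z}$ is algebraic over $K_U(z,e^{\gamma_1z},\ldots,e^{\gamma_rz})$. So (\ref{eq:minimal}) implies
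\begin{equation}\label{eq:td}
\td\big(K_U(z,e^{\gamma_1z},\ldots,e^{\gamma_rz})/K_U\big)\geq r-s.
\end{equation}
The point $(z,e^{\gamma_1z},\ldots,e^{\gamma_rz})$ lies on $W$, which is defined over $K$ and has dimension at most $r-1$. Hence the left side of (\ref{eq:td}) is at most $r-1$, and $s\geq1$.

It follows that $z\in K_U$, since $\gamma_1z\in U+\E$ and $\gamma_1\in K^*$. We also have $e^{\gamma_1z},\ldots,e^{\gamma_sz}\in K_U$, since $\E$ is closed under exponentiation. So (\ref{eq:td}) forces $e^{\gamma_{s+1}z},\ldots,e^{\gamma_rz}$ to be algebraically independent over $K_U$.

Each $y_j(z)$ is an element of $K_U$ times a Laurent monomial in these $r-s$ numbers. Two indices give the same monomial exactly when their frequencies are congruent modulo $\Lambda_z$. So any $\E$-linear relation among the $y_j(z)$ splits into separate relations, one for each congruence class. By minimality, the frequencies of a circuit $I$ at $z$ all lie in one class. Thus $\mu_I\in\Lambda_z$, and $\mu_Iz\in U+\E\subseteq L_0$.
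\end{proof}

\subsection{Rigidity of Circuits}
We now let $z$ range over an entire $\E$-vector space, whether or not $z$ is a zero of $F$. This is what allows us to use algebraic geometry over $\E$.

\begin{lemma}\label{lemma:rigid}
Let $I$ be a block and let $L\subset\C$ be an $\E$-subspace of finite dimension $M$. Then $\varphi_I$ takes at most $n^{2M}$ values on the set
$\{z\in L\mid I\text{ is a circuit at }z\}$.
\end{lemma}

\begin{proof}
Fix an $\E$-basis $b_1,\ldots,b_M$ of $L$, and write $z=z(\zeta):=\sum_l\zeta_lb_l$ with $\zeta\in\E^M$. We give $\E^M$ its Zariski topology. The zero set in $\E^M$ of a polynomial with {\em complex} coefficients is closed, and is cut out by polynomials over $\E$ of no larger degree. To see this, expand the coefficients in a basis of $\C$ over $\E$.

\medskip\noindent
{\bf Step 1: Dependence is an algebraic condition.}
For each index $j$ and each word $\Theta$ of length $\ell$, there is a polynomial $P_{\Theta,j}\in\C[\zeta_1,\ldots,\zeta_M]$, of degree at most $\ell+\deg p_j$, such that
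\begin{equation}\label{eq:words}
\Theta\big(y_j(z(\zeta))\big)=P_{\Theta,j}(\zeta)e^{a_jz(\zeta)}\quad\text{for all }\zeta\in\E^M.
\end{equation}
This is clear for $\ell=0$. It follows in general by induction, because $D\zeta_l=0$ and therefore
\[
D\big(P(\zeta)e^{a_jz(\zeta)}\big)=\Big(P^D(\zeta)+P(\zeta)\sum_l\zeta_lD(a_jb_l)\Big)e^{a_jz(\zeta)}.
\]
Here $P^D$ is obtained by applying $D$ to the coefficients of $P$.

For non-empty $J\subseteq I$, let $Y_J$ be the set of $\zeta\in\E^M$ for which the numbers $y_j(z(\zeta))$, $j\in J$, are linearly dependent over $\E$. Put $q:=\#J$. By Lemma \ref{lemma:wronski} and (\ref{eq:words}), $Y_J$ is the common zero set of all the determinants
\[
\det\big(P_{\Theta_k,j}\big)_{1\leq k\leq q,\ j\in J},
\]
where the $\Theta_k$ are words of length at most $q-1$. These determinants have degree at most $q(q-1)+(n-q)\leq n^2$.

So $Y_J$ is closed. Moreover, $Y_I$ has at most $n^{2M}$ irreducible components. Indeed, by B\'ezout's inequality, the sum of $\deg(Y)\,n^{2\dim Y}$ over the components $Y$ of a closed set cannot increase when we intersect that set with a hypersurface of degree at most $n^2$. For $\E^M$ itself this sum is $n^{2M}$, and finitely many such intersections produce $Y_I$.

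The set of $\zeta$ for which $I$ is a circuit at $z(\zeta)$ is the open subset
$\Omega:=Y_I\setminus\bigcup_{\emptyset\neq J\subsetneq I}Y_J$ of $Y_I$. It now suffices to prove that $\varphi_I(z(\zeta))$ is constant on every component $Y$ of $Y_I$ that meets $\Omega$.

\medskip\noindent
{\bf Step 2: On a component, the exponentials lie in a fixed field.}
Let $m:=\#I$ and pick $\zeta^0\in Y\cap\Omega$. By Lemma \ref{lemma:wronski}, there are words $\Theta_1,\ldots,\Theta_{m-1}$ such that the $(m-1)\times m$ matrix
\[
A(\zeta):=\big(P_{\Theta_k,j}(\zeta)\big)_{1\leq k\leq m-1,\ j\in I}
\]
has rank $m-1$ at $\zeta^0$. Let $Y^\circ$ be the set of points of $Y\cap\Omega$ where $A$ has rank $m-1$. This is a non-empty open subset of $Y$. Let $K_1$ be the field generated over $\E$ by the $a_j$, the $b_l$, and the coefficients of the entries of $A$. Note that $K_1$ is finitely generated over $\E$.

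Let $\zeta\in Y^\circ$ and $z:=z(\zeta)$. Since $I$ is a circuit at $z$, there is a relation $\sum_{j\in I}c_jy_j(z)=0$ with all $c_j\in\E^*$. Applying the $\Theta_k$, we see that the vector $(c_je^{a_jz})_{j\in I}$ lies in the kernel of $A(\zeta)$. This kernel is a line defined over $K_1$. So, for all $j,j'\in I$, the number $(a_j-a_{j'})z$ belongs to
\[
G:=\{x\in K_1\mid e^x\in K_1\}.
\]
By Ax's Theorem, the image of $G$ in $\C/\E$ spans a $\Q$-vector space of dimension at most $\td(K_1/\E)$, which is finite.

\medskip\noindent
{\bf Step 3: Constancy.}
Fix $j,j'\in I$, and let $\psi:\C\to\E$ be any $\E$-linear map with $\psi(1)=0$. The function
\[
\zeta\longmapsto\psi\big((a_j-a_{j'})z(\zeta)\big)
\]
is a linear form on $\E^M$. By Step 2, its values on $Y^\circ$ lie in a finite-dimensional $\Q$-subspace of $\E$. A non-constant regular function on an irreducible variety over the algebraically closed field $\E$ takes all but finitely many values in $\E$. Since $\E\supseteq\Qbar$ has infinite dimension over $\Q$, our linear form must be constant on $Y^\circ$, and hence on $Y$. The maps $\psi$ separate the points of $\C/\E$. So $\varphi_I(z(\zeta))$ is constant on $Y$.
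\end{proof}

Let us call $(I,\varphi_I(z))$ a {\em label} of $z$ whenever $I$ is a circuit at $z$.

\begin{cor}\label{cor:labels}
The points of $Z(F)$ have at most $N_0:=n^{4n^2+n}$ distinct labels in total.
\end{cor}

\begin{proof}
There are at most $2^n\leq n^n$ blocks. For each block $I$, Lemma \ref{lemma:confine} lets us apply Lemma \ref{lemma:rigid} with $L=\mu_I^{-1}L_0$ and $M\leq2n^2$.
\end{proof}

\section{The Proofs of Our Main Results: Theorems \ref{thm:descent} and \ref{thm:generic}}

\subsection{The Proof of Theorem \ref{thm:descent}}\label{sub:descent}
If $n=1$ then $Z(F)$ is empty. So assume $n\geq2$, and keep the notation of Section \ref{sec:circuits}. At most $n$ points are roots of some $p_j$. We put those that lie in $Z(F)$ into $Z_0$.

At any other $z\in Z(F)$, the terms of each member of $F$ are nonzero and sum to $0$. So there is at least one circuit at $z$. Let $\Delta(z)$ be the set of nonzero differences $a_j-a_{j'}$ such that $j$ and $j'$ lie in a common circuit at $z$. There are two cases.

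\medskip\noindent
{\bf Case 1: There are $\mu,\mu'\in\Delta(z)$ with $\mu/\mu'\notin\E$.}
Let $I$ and $I'$ be circuits at $z$, possibly equal, that give rise to $\mu$ and $\mu'$. Suppose $z'$ also has the labels $(I,\varphi_I(z))$ and $(I',\varphi_{I'}(z))$. Then $\mu(z-z')$ and $\mu'(z-z')$ both lie in $\E$, which forces $z=z'$. So $z$ is determined by a pair of its labels. By Corollary \ref{cor:labels} there are at most $N_0^2$ zeros in this case, and we put them into $Z_0$ as well. Then
\[
\#Z_0\leq n+n^{8n^2+2n}\leq n^{10n^2}.
\]

\medskip\noindent
{\bf Case 2: All ratios of elements of $\Delta(z)$ lie in $\E$.}
Assign to each such zero one of its labels. This divides these zeros into $N\leq N_0$ classes. Consider the $\nu$-th class, let $I$ be the block in its label, put $\mu_\nu:=\mu_I$, and pick a zero $z_\nu$ in the class. Every $z$ in the class then satisfies
\begin{equation}\label{eq:class}
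\mu_\nu(z-z_\nu)\in\E\quad\text{and}\quad\Delta(z)\subset\mu_\nu\E.
\end{equation}

Split each member of $F$ into {\em pieces}, by grouping together the terms whose frequencies are congruent modulo $\mu_\nu\E$. We claim that every piece vanishes at every $z$ in the class. The space of $\E$-linear relations among the values at $z$ of the terms of one member is spanned by relations supported on circuits. By (\ref{eq:class}), each circuit lies within a single piece. So the restriction of any relation to a piece is again a relation. Applying this to the relation with all coefficients equal to $1$ proves the claim.

Let $g=\sum_{j\in J}y_j$ be a piece, and let $a$ be one of its frequencies. For a new complex variable $w$ we have
\[
g\Big(z_\nu+\frac{w}{\mu_\nu}\Big)=e^{aw/\mu_\nu}\sum_{j\in J}p_j\Big(z_\nu+\frac{w}{\mu_\nu}\Big)e^{a_jz_\nu}\,e^{(a_j-a)w/\mu_\nu}.
\]
The last sum is a nonzero exponential polynomial in $w$ with frequencies in $\E\cap\mu_\nu^{-1}\Lambda(F)$. Choose an $\E$-basis $\theta_1,\ldots,\theta_q$ for the $\E$-span of its coefficients. Expanding in this basis gives
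\begin{equation}\label{eq:expand}
g\Big(z_\nu+\frac{w}{\mu_\nu}\Big)=e^{aw/\mu_\nu}\sum_{l=1}^q\theta_l\,g_l(w),
\end{equation}
where each $g_l$ is defined over $\E$ and has frequencies in $\E\cap\mu_\nu^{-1}\Lambda(F)$. Let $F_\nu$ consist of all the nonzero $g_l$ coming from all the pieces. Then $F_\nu$ is defined over $\E$, it satisfies $\mu_\nu\Lambda(F_\nu)\subseteq\Lambda(F)\cap\mu_\nu\E$, and it consists of exponential sums if $F$ does.

The substitution $z=z_\nu+w/\mu_\nu$ is an automorphism of $\cR$. By (\ref{eq:expand}), it carries every member of $F$ into the ideal generated by $F_\nu$. So $F_\nu$ is coprime, and $z_\nu+\mu_\nu^{-1}Z(F_\nu)\subseteq Z(F)$.

Conversely, let $z$ lie in the $\nu$-th class and put $w:=\mu_\nu(z-z_\nu)$. By (\ref{eq:class}) we have $w\in\E$, so every $g_l(w)$ lies in $\E$. The left side of (\ref{eq:expand}) vanishes by our claim, and the $\theta_l$ are linearly independent over $\E$. So every $g_l(w)$ is $0$, that is, $z\in z_\nu+\mu_\nu^{-1}Z(F_\nu)$. This gives the stated decomposition of $Z(F)$. \qed

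\subsection{The Proofs of Corollaries \ref{cor:countable} and \ref{cor:rho} and Theorem \ref{thm:generic}}\label{sub:generic}

\begin{proof}[Proof of Corollary \ref{cor:countable}]
Assume the conjecture for coprime pairs defined over $\E$. By Theorem \ref{thm:descent}, it suffices to show that any coprime system $f_1,\ldots,f_m$ defined over $\E$ has finitely many zeros. We may assume that $f_1$ is not a unit.

For each of the finitely many irreducible factors $P$ of $f_1$ in $\cR_\Gamma$, the vectors $c\in\C^m$ for which $P$ divides $\sum_lc_lf_l$ form a proper subspace. Choose $c\in\Z^m$ outside all these subspaces and put $g:=\sum_lc_lf_l$. The pair $(f_1,g)$ is defined over $\E$, and is coprime by Lemma \ref{lemma:codim}. So $Z(f_1,g)$ is finite, and it contains $Z(f_1,\ldots,f_m)$. If we start from exponential sums then only exponential sums occur in this argument.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rho}]
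Every system $F_\nu$ in Theorem \ref{thm:descent} satisfies $\dim_\Q\Lambda(F_\nu)\leq\rho$. So, by Proposition \ref{prop:low}, each $Z(F_\nu)$ is finite under any of our hypotheses. If $F$ consists of exponential sums and $\rho\leq1$ then each $Z(F_\nu)$ is empty, and thus $Z(F)=Z_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
The field $\E$ is countable by Kirby's Theorem. Let $\Lambda':=\Q\lambda_1+\cdots+\Q\lambda_r$, and suppose that $\Lambda'\cap\mu\E$ has dimension $q\geq1$ over $\Q$. Extend a $\Q$-basis of this intersection to a $\Q$-basis of $\Lambda'$. The first $q$ basis elements span a single line over $\E$, and there are at most $r-q$ others. So $d\leq r-q+1$. Since $\Lambda(F)\subseteq\Lambda'$, we obtain
\[
\rho_\E(\Lambda(F))\leq r-d+1.
\]
All three assertions now follow from Corollary \ref{cor:rho}.
\end{proof}

\end{document}
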